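\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\Ocal{\mathcal O}
\newcommand\Acal{\mathcal A}
\newcommand\Bcal{\mathcal B}
\newcommand\Fcal{\mathcal F}
\newcommand\Hcal{\mathcal H}
\newcommand\Kcal{\mathcal K}
\newcommand\Lcal{\mathcal L}
\newcommand\Ncal{\mathcal N}
\newcommand\Pcal{\mathcal P}
\newcommand\Wcal{\mathcal W}
\newcommand\Zcal{\mathcal Z}
\newcommand\dd{\mathfrak d}
\newcommand\lf{\mathfrak l}
\newcommand\Sd{\mathfrak S_d}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Tr{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Descent in partial weight one]{Descent in the weight for Hilbert modular forms of partial weight one}
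\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $d\ge3$ whose normal closure has the full symmetric group as Galois group. We show that for almost all odd $k$ the space of cusp forms of weight $(k,1,\dots,1)$ and a given level embeds in the space of weight $(1,2,2,1,\dots,1)$ and the same level. There are similar results for even $k$, and for all Galois groups that are not perfect. Hence the absence of non-CM forms in a single weight forces their absence for almost all $k$ in a residue class. We also show that non-CM forms can occur for a positive proportion of the $k$ only if some non-CM newform of small weight is non-ordinary at a positive proportion of the primes. The proof divides by partial Hasse invariants in two different large characteristics, which come from a Goldbach decomposition of the weight.
\end{abstract}

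\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $d$ with ring of integers $\Ocal$, let $I\subset\Ocal$ be a non-zero ideal, and let $\chi$ be a character modulo $I$. We write $S_b(\Gamma_0(I),\chi)$ for the space of holomorphic cusp forms of weight $b=(b_1,\dots,b_d)$. Bruggeman and Miatello \cite[Corollary 4.2]{BM} deduce from their density theorem that this space is non-zero for all but finitely many $b$ of the correct parity with all $b_j\ge2$. They point out that their method gives nothing when some $b_j$ equals $1$.

In such weights the Plancherel measure vanishes, so the trace formula and the sum formula have no main term. One source of forms remains: the theta series attached to totally imaginary quadratic extensions of $F$, called CM forms. Non-CM forms of partial weight one do exist; the first example is due to Moy and Specter \cite{MS}. The basic question is whether they are sporadic, or persist when the weight grows.

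We show that for $d\ge3$ this question about large weights is governed by small weights. For this introduction we assume that $d\geq 3$ and that the normal closure of $F$ has Galois group $\Sd$. The main result, Theorem~\ref{thm-desc}, implies that for every fixed $k_0\ge1$
\begin{equation}\label{intro}
\dim S_{(k,1,1,1,\dots,1)}(\Gamma_0(I),\chi)\;\le\;\dim S_{(k_0,2,2,1,\dots,1)}(\Gamma_0(I),\chi)
\end{equation}
for almost all $k\equiv k_0\bmod 2$. Throughout, ``almost all'' means outside a set of natural density zero. Here are some consequences of the theorem and its proof.

\begin{enumerate}
\item[(i)] \emph{Dimensions.} For almost all $k$, the left hand side of \eqref{intro} is at most a constant times the index of $\Gamma_0(I)$. The constant depends only on $F$.
\item[(ii)] \emph{Vanishing.} If the space on the right vanishes for one $k_0$, then the space on the left vanishes for almost all $k$ of that parity. For the cubic field of discriminant $148$ this gives $S_{(k,1,1)}(\SL_2(\Ocal))=0$ for almost all $k$.
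\item[(iii)] \emph{Complex multiplication.} Fix a sufficiently divisible level and a parity. Either all newforms of weight $(k,1,\dots,1)$ have CM for almost all $k$ of that parity, or there are non-CM forms in \emph{every} weight $(k_0,2,2,1,\dots,1)$ with $k_0\geq 1$ of that parity.
\item[(iv)] \emph{Ordinary primes.} Let $d\ge4$ be even. Suppose that non-CM newforms of weight $(k,1,\dots,1)$ and bounded level exist for a positive proportion of the odd $k$. Then there is a finite set of non-CM newforms of parallel weight two such that at \emph{every} large prime that does not split completely in $F$, one of them is non-ordinary.
\end{enumerate}

We expect that the first alternative in (iii) always holds, but we do not prove this. At a given level we reduce it to a finite verification in one weight, and independently to the existence of ordinary primes for finitely many newforms of small weight. The latter is expected, but is open in general. Our density results do not cover real quadratic fields, and they do not show that the exceptional $k$ are finite in number.
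\smallskip

In parallel weight one the forms correspond to Artin representations, which is the basis of the bounds of Duke \cite{Du}. This tool is absent in partial weight one. Stubley \cite{St} discusses forms of partial weight one in ordinary families. Related problems without a main term have been treated by $p$-adic methods at a fixed prime: Marshall \cite{Ma} and Fu \cite{Fu} bound the dimensions of spaces of cohomological forms over fields with a complex place, and Calegari and Talebizadeh Sardari \cite{CS} prove that only finitely many non-CM elliptic eigenforms of given level have $a_p=0$. We know of no earlier result that excludes non-CM forms of partial weight one for a set of $k$ of density one.

Our starting point is a theorem of Diamond and Kassaei \cite{DK}: in characteristic $\ell$, a form of sufficiently unbalanced weight is divisible by a partial Hasse invariant. Diamond and Sasaki \cite{DS} use Hasse invariants and theta operators to shift forms of partial weight one in a fixed characteristic. We let the characteristic vary with the weight. Write $k=k_0+\ell+\ell'$ with primes $\ell$ and $\ell'$ that do not split completely. Two divisions give
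\[
(k,1,1,\dots)\ \xrightarrow{\ \bmod\ \ell\ }\ (k_0+\ell',2,1,\dots)\ \xrightarrow{\ \bmod\ \ell'\ }\ (k_0,2,2,\dots).
\]
The difficulty is that between the two steps we must return to characteristic zero, while forms of partial weight one need not lift. In \S\ref{s-ub} we show that in weight $(n,2,1,\dots)$ lifting fails for only $O(n^3)$ primes, whatever the degree of $F$. So few $k$ are lost if $\ell'$ is smaller than $k^{1/4}$ by a power of $k$. In \S\ref{s-gold} we find such decompositions by means of a theorem of Matom\"aki, Radziwi{\l\l} and Tao \cite{MRT}, whose exponent $8/33$ lies just below $1/4$. The descent and its consequence for CM forms are proved in \S\ref{s-first}. In \S\ref{s-second} we continue the descent to $k_0\le0$, where it produces non-ordinary forms.

\section{Preliminaries and statement of the results}

\subsection{Holomorphic cusp forms}\label{s-forms}
We assume $d\ge2$. Let $\tau_1,\dots,\tau_d$ be the real embeddings of $F$, let $\dd$ be the different and $D_F$ the discriminant. The fields $\tau_j(F)$ generate a field $L$. The group $G=\mathrm{Gal}(L/\QQ)$ acts faithfully and transitively on $\{1,\dots,d\}$ by $\sigma\circ\tau_j=\tau_{\sigma(j)}$. The standard basis of $\ZZ^d$ is $e_1,\dots,e_d$.

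For an integer $N\ge4$, let $S_b(N)$ be the space of holomorphic cusp forms of weight $b\in\ZZ^d$ on the principal congruence subgroup $\Gamma(N)\subset\SL_2(\Ocal)$. The $b_j$ need not have the same parity. A form $f\in S_b(N)$ has a Fourier expansion $\sum_\xi a_f(\xi)e^{2\pi i\Tr(\xi z)}$, over the totally positive $\xi\in N^{-1}\dd^{-1}$.

The finite group $\Delta=\SL_2(\Ocal/N)$ acts on $S_b(N)$. We write
\[ S_b(N)\preceq S_{b'}(N) \]
if there is a $\Delta$-equivariant linear injection of the first space into the second.

\subsection{Automorphic representations}\label{s-reps}
By a \emph{newform of weight $b$} we mean a cuspidal automorphic representation $\pi$ of $\GL_2$ over $F$, with central character of finite order, whose component at $\tau_j$ is the discrete series, or its limit, of lowest weight $b_j$. We consider only vectors in $\pi$ that have lowest weight at the infinite places. Such a vector restricts to a holomorphic cusp form of weight $b$ on some congruence subgroup.

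Let $K(N)$ be the principal congruence subgroup of level $N$ in $\GL_2(\widehat\Ocal)$. By Chevalley's theorem we can fix a multiple $N_1$ of $N$ such that each unit that is $1$ modulo $N_1$ is the square of a unit that is $1$ modulo $N$. Every element of $S_b(N)$ then extends by zero to an adelic form fixed by $K(N_1)$. Let $\Pi_b(N)$ be the finite set of newforms of weight $b$ that contain a $K(N_1)$-fixed vector restricting to a non-zero element of $S_b(N)$. These restrictions span $S_b(N)$.

A newform $\pi$ \emph{has CM} if $\pi\cong\pi\otimes\eta$, where $\eta$ is the character of a totally imaginary quadratic extension of $F$. The restrictions of its vectors are \emph{CM forms}.

If $\pi$ is unramified at a prime ideal $\lf$, let $t_\pi(\lf^h)$ be the Hecke eigenvalues in the unitary normalization. They are algebraic; see \cite[\S2]{Sh}.

\begin{defn}\label{def-ord}
Let $\pi$ have weight $b$, and let $\ell$ be a prime number that is coprime to $D_F$ and to the conductor of $\pi$. For $\lf\mid\ell$ and a valuation $v$ of $\overline\QQ$ with $v(\ell)=1$, let $s(\lf,v)$ be the sum of the $b_j-1$ over those $j$ for which $v$ is positive on $\tau_j(\lf)$. We call $\pi$ \emph{ordinary at $\ell$} if $v(t_\pi(\lf))=-\frac12s(\lf,v)$ whenever $s(\lf,v)>0$.
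\end{defn}

In parallel weight two this says that the algebraic integers $(N\lf)^{1/2}t_\pi(\lf)$, with $\lf\mid\ell$, are coprime to $\ell$.

\subsection{Main results}
Let $d\ge3$. We consider the weights $(k,u)=(k,u_2,\dots,u_d)$, with $u$ fixed, in either of the following cases.
\begin{enumerate}
\item[(A)] $G$ has a non-trivial abelian quotient, and $u=(1,\dots,1)$.
\item[(B)] $G=\Sd$, $u_2=u_3=1$, and the other $u_j\ge1$ are arbitrary.
\end{enumerate}
Case (A) includes all fields for which $G$ is solvable or $D_F$ is not a square. For $k_0\in\ZZ$, let $\Wcal(k_0)$ be the set of the weights
\[ (k_0,u)+e_i+e_{i'}, \]
where $i,i'\ge2$ are any two distinct indices in case (A), and $(i,i')=(2,3)$ in case (B). In case (B) we put $Q=2$ and $m=0$. In case (A), $Q\ge1$ and $m$ are integers that depend only on $F$; they are chosen in \S\ref{s-frob}.

\begin{thm}\label{thm-desc}
Let $N\ge4$ and $k_0\ge1$. For almost all $k\equiv k_0+m\bmod Q$ there is a weight $b\in\Wcal(k_0)$ such that $S_{(k,u)}(N)\preceq S_b(N)$.
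\end{thm}

\begin{cor}
Let $k_0\ge1$. For almost all $k\equiv k_0+m\bmod Q$,
\[ \dim S_{(k,u)}(\Gamma_0(I),\chi)\le\max_{b\in\Wcal(k_0)}\dim S_b(\Gamma_0(I),\chi). \]
In particular, the left hand side is $O_{F,u}\bigl([\SL_2(\Ocal):\Gamma_0(I)]\bigr)$ for almost all $k$.
\end{cor}
\begin{proof}
Choose $N\in I$ and pass to the $\chi$-eigenspaces for the image of $\Gamma_0(I)$ in $\Delta$. For the last statement take $k_0=1,\dots,Q$, and use that in a fixed weight the dimension is bounded by a multiple of the index.
\end{proof}

Fix $\alpha\in\Ocal$ of negative norm, and put $N_F=\bigl(4D_F\,N_{F/\QQ}(\alpha)\bigr)^2$. Let $\Kcal(N)$ be the set of $k\ge2$ for which there is a non-CM newform of weight $(k,u)$ with conductor dividing $N$. This set can only grow when $N$ is replaced by a multiple, so we assume $N_F\mid N$ in the next two theorems.

\begin{thm}\label{thm-cm}
Let $N_F\mid N$ and $k_0\ge1$. Suppose that $S_b(N)$ is spanned by CM forms for each $b\in\Wcal(k_0)$. Then the set of $k\in\Kcal(N)$ with $k\equiv k_0+m\bmod Q$ has density zero.
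\end{thm}

\begin{thm}\label{thm-ord}
Let $N_F\mid N$.
\begin{enumerate}
\item[a)] Suppose that each non-CM newform in the finitely many sets $\Pi_b(N)$, with $b\in\Wcal(\nu+2)$ and $0\le\nu<Q$, is ordinary at a set of primes of density one. Then $\Kcal(N)$ has density zero.
\item[b)] Let $G=\Sd$, $d\ge4$, $u=(1,\dots,1)$ and $\nu\in\{0,1\}$. Suppose that there are infinitely many primes, not split completely in $F$, at which all non-CM newforms in $\Pi_{(\nu+2,2,\dots,2)}(N)$ are ordinary. Then the set of $k\in\Kcal(N)$ with $k\equiv\nu+d-1\bmod2$ has density zero.
\end{enumerate}
\end{thm}

\section{Reduction modulo a large prime}

\subsection{The integral model}
Put $L'=L(e^{2\pi i/N})$ and $R=\Ocal_{L'}[1/N_0]$, where $N_0$ is a multiple of $ND_F|\Delta|$. We shall enlarge $N_0$ finitely many times. For a non-zero prime $\lambda$ of $R$ we write $\kappa_\lambda$ for the residue field, $\ell$ for its characteristic, and $\sigma_\lambda\in G$ for the Frobenius element. When $\lambda$ runs over the primes above $\ell$, the element $\sigma_\lambda$ runs over a conjugacy class.

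We use the following standard facts; see \cite{Ra}, \cite{Ka} and \cite{AG}. The Hilbert modular variety of $\Gamma(N)$ has a smooth model $X$ over $R$ with geometrically irreducible fibres. It has a smooth projective toroidal compactification $\overline X$, and a minimal compactification that adds finitely many cusps. There are line bundles $\omega_1,\dots,\omega_d$ on $\overline X$, and we put $\omega^b=\bigotimes_j\omega_j^{b_j}$. For an $R$-algebra $A$, Koecher's principle gives
\[ M_b(A):=H^0(X_A,\omega^b)=H^0(\overline X_A,\omega^b). \]
Let $S_b(A)$ be the submodule of sections that vanish on the boundary. The group $\Delta$ acts on these modules, and $S_b(R)\otimes\mathbb C=S_b(N)$. A form over a field is determined by its $q$-expansion at $\infty$.

The reduction map $S_b(R_\lambda)\otimes\kappa_\lambda\to S_b(\kappa_\lambda)$ is injective.

\begin{defn}
A prime $\ell$ is \emph{exceptional for $b$} if $\ell\mid N_0$, or if this map is not surjective for some $\lambda\mid\ell$.
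\end{defn}

By semicontinuity, a fixed weight has only finitely many exceptional primes.

\subsection{Three known results}
For each $i$ there is a partial Hasse invariant $H_i$ over $\kappa_\lambda$, of weight $\ell e_{\sigma_\lambda^{-1}(i)}-e_i$. It is invariant under $\Delta$, and its $q$-expansion at each cusp is a non-zero constant.

\begin{thm}[{\cite[Theorem 1.1]{DK}}]\label{thm-DK}
If $\ell\, b_i<b_{\sigma_\lambda^{-1}(i)}$, then every element of $M_b(\kappa_\lambda)$ is divisible by $H_i$.
\end{thm}

The partial theta operator $\Theta_i$ multiplies the coefficient of $q^\xi$ by $\tau_i(\xi)\bmod\lambda$.

\begin{thm}[{\cite[\S\S12--15]{AG}, \cite[Theorem 8.2.2]{DS}}]\label{thm-theta}
Let $f\in M_b(\kappa_\lambda)$. Then $\Theta_if$ is divisible by $H_i$ if and only if $f$ is divisible by $H_i$ or $\ell\mid b_i$.
\end{thm}

The third result is the special case for Hilbert modular varieties, and for one chamber of weights, of the vanishing theorem of Lan and Suh.

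\begin{thm}[{\cite[\S8]{LS}}]\label{thm-LS}
There is a constant $c=c(F,N)$ with the following property. Let $b_1\ge c$, and $b_j\le-c$ for $j\ge2$. Let $\kappa$ be $L'$, or a field $\kappa_\lambda$ with $\ell>c\sum_j|b_j|$. Then $H^q(\overline X_\kappa,\omega^b)=0$ for $q<d-1$.
\end{thm}

\subsection{One step of the descent}

\begin{lem}\label{lem-step}
Let $b$ be a weight with $b_1\ge1$, and with $b_i=2$ for some $i\ne1$. Suppose that $\ell$ is not exceptional for $b$, and that $\sigma_\lambda(1)=i$ for some $\lambda\mid\ell$. Then
\[ S_{b+\ell e_1-e_i}(N)\preceq S_b(N). \]
\end{lem}
\begin{proof}
Put $b'=b+\ell e_1-e_i$. Then $\ell b'_i=\ell<b'_1$. By Theorem~\ref{thm-DK}, division by $H_i$ is defined on $S_{b'}(\kappa_\lambda)$. It preserves cuspidality and commutes with $\Delta$. We obtain equivariant injections
\[ S_{b'}(R_\lambda)\otimes\kappa_\lambda\longrightarrow S_{b'}(\kappa_\lambda)\longrightarrow S_b(\kappa_\lambda)=S_b(R_\lambda)\otimes\kappa_\lambda . \]
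Lift the composite to a linear map of the free modules $S_{b'}(R_\lambda)\to S_b(R_\lambda)$, and average it over $\Delta$, whose order is invertible. The result is equivariant and has the same reduction. So it is injective.
\end{proof}

\section{Upper bound for the number of exceptional primes}\label{s-ub}

\begin{prop}\label{prop-exc}
Let $d\ge3$ and fix $w\in\ZZ^{d-1}$. The number of primes that are exceptional for the weight $(n,w)$ is $O_{F,N,w}(n^3)$ for $n\geq 1$.
\end{prop}

The exponent matters. An estimate of determinants on $\overline X$ would give $n^{d+1}$, which is too large for our purpose. We first move the problem to a surface that does not depend on $n$.

\subsection{Restriction to a surface}

\begin{lem}\label{lem-surf}
After enlarging $N_0$, there is a closed subscheme $Y\subset X$, smooth and projective over $R$ with geometrically irreducible fibres of dimension two, and a constant $c_1$, such that the restriction map
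\[ M_{(n,w)}(\kappa)\longrightarrow H^0(Y_\kappa,\omega^{(n,w)}) \]
is bijective for all $n\ge c_1$, if $\kappa=L'$, or if $\kappa=\kappa_\lambda$ with $\ell>c_1n$.
\end{lem}
\begin{proof}
Choose $h\ge c+\max_j|w_j|$ such that $\omega^{\mathbf h}$, with $\mathbf h=(h,\dots,h)$, comes from a very ample line bundle on the minimal compactification. By Bertini's theorem, $d-2$ general sections over $L'$ cut out a smooth, geometrically irreducible surface. It avoids the cusps, since $d-2\ge1$. After enlarging $N_0$, the sections are defined over $R$ and their zero scheme $Y$ has these properties on every fibre.

The Koszul complex of the sections resolves $\Ocal_{Y_\kappa}$ on $\overline X_\kappa$. Its term in degree $-t$ is a sum of copies of $\omega^{-t\mathbf h}$. So the restriction map is bijective provided that
\[ H^{t-1}(\overline X_\kappa,\omega^{(n,w)-t\mathbf h})=H^{t}(\overline X_\kappa,\omega^{(n,w)-t\mathbf h})=0\qquad(1\le t\le d-2). \]
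For large $n$ these weights have first entry at least $c$ and all other entries at most $-c$. The degrees are less than $d-1$. So Theorem~\ref{thm-LS} applies.
\end{proof}

\subsection{Jumps of the dimension on a surface}

\begin{lem}\label{lem-jump}
Let $Y$ be smooth and projective over $R$ with geometrically irreducible fibres of dimension two, and let $\Fcal$ and $\Lcal$ be line bundles on $Y$. For large $n$, the number of $\lambda$ with
\[ \dim H^0(Y_{\kappa_\lambda},\Fcal\Lcal^n)>\dim H^0(Y_{L'},\Fcal\Lcal^n) \]
is $O(n^3)$.
\end{lem}
\begin{proof}
We may discard finitely many primes that do not depend on $n$. Choose a very ample bundle $\Bcal$ such that $\Acal=\Lcal\Bcal$ is very ample too. Choose sections $s,t$ of $\Bcal$ with only finitely many common zeros on each fibre. For large $n$, the module $V_n=H^0(Y,\Fcal\Acal^n)$ is projective of rank $O(n^2)$, and its formation commutes with passage to the fibres. Consider
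\[ \Phi_n:V_n\oplus V_n\longrightarrow H^0(Y,\Fcal\Acal^n\Bcal^n),\qquad(f_1,f_2)\longmapsto t^nf_1-s^nf_2 . \]
On a fibre, a pair in the kernel defines a section $f_1/s^n=f_2/t^n$ of $\Fcal\Lcal^n$ outside finitely many points, hence everywhere. So on each fibre the kernel is $H^0(\Fcal\Lcal^n)$. We have to count the $\lambda$ at which the rank of $\Phi_n$ is smaller than its generic value $\varrho=O(n^2)$.

The module $\bigoplus_nV_n$ is finitely generated over the symmetric algebra of $H^0(Y,\Acal)$. Hence $V_n\oplus V_n$ has a set of generators whose images under $\Phi_n$ are, up to sign, products of at most $2n+1$ sections from a fixed finite list.

Choose a non-empty affine open subscheme $\operatorname{Spec}A\subset Y$ on which all the bundles are trivial, and such that $A$ is free of finite rank over $R[y_1,y_2,1/\delta]$ for some polynomial $\delta$. We may assume that $\delta$ has coefficients in $\Ocal_{L'}$ and is non-zero modulo each $\lambda$. Each section in the list acts on $A$ by a fixed matrix over this ring. Multiply the images of the generators by $(N_0\delta)^{c_2n}$, with a suitable constant $c_2$. Their coordinates become polynomials of degree $O(n)$, with coefficients in $\Ocal_{L'}$ all of whose conjugates are at most $e^{O(n)}$ in absolute value.

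Let $P$ be the matrix whose columns list these coefficients, one column for each generator. It has rank $\varrho$ over $L'$. A linear relation between the images on $Y_{\kappa_\lambda}$ gives the same relation between the columns of $P\bmod\lambda$. So if the rank of $\Phi_n$ drops at $\lambda$, then $\lambda$ divides every $\varrho\times\varrho$ minor of $P$. The conjugates of a non-zero minor are at most $\varrho!\,e^{O(n\varrho)}=e^{O(n^3)}$. Hence it has $O(n^3)$ prime divisors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-exc}]
We may assume that $n$ is large and that $\ell>c_1n$. The weight $b=(n,w)$ is not parallel, so $M_b(L')=S_b(L')$. If $\ell\nmid N_0$ is exceptional, it follows that $\dim M_b(\kappa_\lambda)>\dim M_b(L')$ for some $\lambda\mid\ell$. Now apply Lemma~\ref{lem-surf}, and Lemma~\ref{lem-jump} with $\Lcal=\omega_1$ and $\Fcal=\omega^{(0,w)}$.
\end{proof}

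\section{Sums of two primes}\label{s-gold}

\subsection{Choice of the Frobenius classes}\label{s-frob}
Let $Q_F$ be the least common multiple of $2$ and the conductor of the maximal abelian subfield of $L$. There is a surjection $(\ZZ/Q_F)^\ast\to G^{\mathrm{ab}}$, which sends a prime to the image of its Frobenius class.

\begin{defn}
Let $r,r'\in(\ZZ/Q_F)^\ast$, and let $C$ be a conjugacy class of $G$ with the same image in $G^{\mathrm{ab}}$ as $r'$. The triple $(r,r',C)$ is \emph{admissible} if the following holds. Every $\sigma\in G$ with the same image as $r$ has a conjugate $\sigma_1$ such that, for some $\rho\in C$, the indices $1$, $i=\sigma_1(1)$ and $i'=\rho(1)$ are distinct. In case (B) we require that $(i,i')=(2,3)$.
\end{defn}

\begin{lem}\label{lem-adm}
In case {\rm(A)} there is an admissible triple. In case {\rm(B)} every even class modulo $Q_F$ has the form $r+r'$ for some admissible triple.
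\end{lem}
\begin{proof}
Consider case (A). If $G$ is abelian, it acts regularly and has order $d\ge3$. We let $r$ and $r'$ correspond to two distinct non-trivial elements.

Let $G$ be non-abelian, and choose $r$ with non-trivial image. Each $\sigma$ with that image has a conjugate that moves $1$. So it suffices to find a class $C$ of elements without fixed points for which $\rho(1)$ takes at least two values on $C$. Suppose that there is none. Then the conjugates of an element without fixed points all agree at $1$, hence by transitivity everywhere. So all such elements are central. Let $D$ be the subgroup that they generate, and let $\mathrm{fix}(g)$ be the number of fixed points of $g$. The sum of $\mathrm{fix}(g)-1$ over $G$ is zero, and the terms with $g\notin D$ are non-negative. So the sum over $D$ is at most zero, which means that $D$ is transitive. A faithful permutation group with a transitive central subgroup equals that subgroup. This is a contradiction.

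Consider case (B). Each non-trivial conjugacy class of $\Sd$ contains elements that send $1$ to any given other index, and there are non-trivial classes of both signs. Let $\chi_F$ be the quadratic Dirichlet character that corresponds to the sign. Given an even class $n$, we need a unit $r$ such that $\chi_F(r)=-1$ and $n-r$ is a unit. The second condition is empty at $2$ and excludes at most one unit modulo each odd prime. If the conductor of $\chi_F$ is even, we adjust the value of $\chi_F(r)$ at $2$. Otherwise it has a prime factor $p\ge5$, since $\chi_F$ is even. There are at least two residues and two non-residues modulo $p$, so we can adjust the value at $p$.
\end{proof}

In case (A) we fix an admissible triple, and put $Q=Q_F$ and $m=r+r'$.

\subsection{One large and one small prime}
We use the following case of \cite[Theorem 1.3(i)]{MRT}. Let $B=x^{0.245}$; note that $\frac8{33}<0.245<\frac14$. For all but $O(B\log^{-4}x)$ integers $h$ with $|h|\le B$,
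\begin{equation}\label{HL}
\sum_{x<n\le2x}\Lambda(n)\Lambda(n+h)=\mathfrak s(h)\,x+O(x\log^{-4}x),
\end{equation}
where $\mathfrak s(h)=\prod_{p\mid h}\frac p{p-1}\prod_{p\nmid h}\bigl(1-(p-1)^{-2}\bigr)$.

\begin{prop}\label{prop-gold}
Let $(r,r',C)$ be admissible, and let $\Zcal$ be a set of primes of density zero. Let $\Pcal$ be the set of primes in $(B/2,B]$ that are not in $\Zcal$, are congruent to $r'$ modulo $Q_F$, and have Frobenius class $C$. Then all but $o(x)$ of the integers $n\in(x,2x]$ with $n\equiv r+r'\bmod Q_F$ have the form $\ell+\ell'$, with $\ell$ prime and $\ell'\in\Pcal$.
\end{prop}
\begin{proof}
Only $O(B\sqrt x)=o(x)$ of these $n$ are the sum of a proper prime power and an element of $\Pcal$. So it suffices to bound the set $\mathcal E$ of those $n$ for which $\Lambda(n-p)=0$ for all $p\in\Pcal$.

Fix $z>Q_F$ and put $W=Q_F\prod_{p\le z,\ p\nmid Q_F}p$. Below, $x$ is large in terms of $z$, and the constants in $\ll$ and $O$ do not depend on $z$. Let $a$ be a unit modulo $W$ with $a\equiv r'\bmod Q_F$, let $\Pcal_a$ be the set of $p\in\Pcal$ with $p\equiv a\bmod W$, and put $J=|\Pcal_a|$. The intersection of $L$ with the $W$-th cyclotomic field is the maximal abelian subfield of $L$. So Chebotarev's theorem gives
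\[ J\sim\frac{|C|\,|G^{\mathrm{ab}}|}{2|G|}\cdot\frac B{\varphi(W)\log B}. \]
Put $T(n)=\sum_{p\in\Pcal_a}\Lambda(n-p)$ and $T_0=JW/\varphi(W)$. Let $\sum^\ast$ denote summation over the $n\in(x,2x]$ with $(n-a,W)=1$. The prime number theorem gives $\sum^\ast T(n)\sim xJ$. Hence
\begin{equation}\label{var}
{\sum}^\ast\bigl(T(n)-T_0\bigr)^2\le\sum_{x<n\le2x}T(n)^2-(1+o(1))\,xJT_0 .
\end{equation}

We expand $T(n)^2$ as a sum over pairs $p,p'\in\Pcal_a$. A shift of the range of $n$ by $p$ costs $O(B\log^2x)=o(x)$ for each pair. There are $O(JB\log^{-4}x)$ pairs for which $p=p'$ or \eqref{HL} fails for $h=p-p'$, and each of them contributes $O(x\log^2x)$. Thus
\[ \sum_{x<n\le2x}T(n)^2\le x\sum_{p\ne p'}\mathfrak s(p-p')+o(xJ^2). \]
Since $W$ divides $p-p'$, we have
\[ \mathfrak s(p-p')\le\frac W{\varphi(W)}\sum_{e\mid p-p',\ (e,W)=1}\frac1{\varphi(e)}. \]
Here $e=1$ or $e>z$. For $z<e\le\sqrt B$, the Brun--Titchmarsh inequality shows that $O(J^2/\varphi(e))$ pairs satisfy $e\mid p-p'$. For $e>\sqrt B$ there are at most $JB/e$ such pairs with $p\ne p'$. Summing over $e$ we find $\sum_{p\ne p'}\mathfrak s(p-p')\le JT_0\,(1+O(1/z))$. So the left hand side of \eqref{var} is $O(xJT_0/z)$, and
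\[ \#\{n\in\mathcal E:(n-a,W)=1\}\ll\frac xz\cdot\frac{\varphi(W)}W . \]

Now we average over $a$. For each $n\equiv r+r'\bmod Q_F$, the proportion of the $a$ with $(n-a,W)=1$ is at least
\[ \prod_{2<p\le z}\frac{p-2}{p-1}\gg\frac{\varphi(W)}W . \]
Hence $|\mathcal E|\ll x/z$. Since $z$ is arbitrary, $|\mathcal E|=o(x)$.
\end{proof}

\section{Descent, first stage}\label{s-first}

\subsection{Removal of the large prime}
In the next proposition $k_0$ may be zero or negative.

\begin{prop}\label{prop-large}
Let $k_0\in\ZZ$, and let $\Zcal$ be a set of primes of density zero. For almost all $k\equiv k_0+m\bmod Q$ there are a prime $\ell'\notin\Zcal$, a prime $\lambda'\mid\ell'$ of $R$, and indices $i,i'$ as in the definition of $\Wcal(k_0)$, such that
\[ \sigma_{\lambda'}(1)=i'\qquad\text{and}\qquad S_{(k,u)}(N)\preceq S_{(k_0+\ell',u)+e_i}(N). \]
\end{prop}
\begin{proof}
By Lemma~\ref{lem-adm} we may assume that $k-k_0\equiv r+r'\bmod Q_F$ for a fixed admissible triple. It suffices to show that there are $o(x)$ exceptions with $x<k-k_0\le2x$.

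First we discard all $k$ of the form $\ell+n$, where $1\le n\le2B$ and $\ell$ is exceptional for one of the weights $(n,u)+e_i$, $2\le i\le d$. By Proposition~\ref{prop-exc} this removes
\[ O(B^4)=O(x^{0.98}) \]
integers. By Proposition~\ref{prop-gold}, all but $o(x)$ of the other $k$ can be written as $k_0+\ell+\ell'$ with $\ell$ prime and $\ell'\in\Pcal$. Then $\ell\equiv r\bmod Q_F$. Admissibility provides $\lambda\mid\ell$ and $\lambda'\mid\ell'$ for which $i=\sigma_\lambda(1)$ and $i'=\sigma_{\lambda'}(1)$ are as required. For large $x$ we have $1\le k_0+\ell'\le2B$, so $\ell$ is not exceptional for $b=(k_0+\ell',u)+e_i$. Since $(k,u)=b+\ell e_1-e_i$, Lemma~\ref{lem-step} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-desc}]
Apply Proposition~\ref{prop-large}, with $\Zcal$ the finite set of primes that are exceptional for some weight in $\Wcal(k_0)$. Then apply Lemma~\ref{lem-step} to the weight $(k_0,u)+e_i+e_{i'}$, the prime $\ell'$ and the index $i'$.
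\end{proof}

\subsection{Detection of complex multiplication}
The relation $\preceq$ remembers only the action of $\Delta$. We show that this is enough to recognize forms without CM.

Let $N_F\mid N$. Denote by $S_b(N)^\psi$ the space of forms whose Fourier coefficients are supported in the coset
\[ \Xi=\alpha/N+\dd^{-1}. \]
It is the eigenspace of the upper unipotent subgroup of $\Delta$ for the character $\psi(y)=e^{2\pi i\Tr(\alpha y/N)}$. So if $S_b(N)\preceq S_{b'}(N)$ and $S_{b'}(N)^\psi=0$, then $S_b(N)^\psi=0$.

\begin{lem}\label{lem-cm}
Let $N_F\mid N$.
\begin{enumerate}
\item[a)] A CM form in $S_b(N)$ has no non-zero Fourier coefficient in $\Xi$.
\item[b)] If $b_1\ge2$ and there is a non-CM newform of weight $b$ with conductor dividing $N$, then $S_b(N)^\psi\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the Kirillov models of the local components, for the standard additive character. For the restriction of a pure tensor, the Fourier coefficient at a totally positive $\xi$ is a non-zero multiple of the product of the values at $\xi$ of the local vectors at the finite places.

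a) Let the form be the restriction of a vector in $\pi\cong\pi\otimes\eta$. By averaging we may assume that the vector is fixed by $\SL_2(\Ocal_v)$ for all finite $v\nmid N$. At such a place $\pi_v$ is a twist of an unramified representation. Its $\SL_2(\Ocal_v)$-fixed vectors form a line, and a generator does not vanish anywhere on $\Ocal_v^\ast$. Multiplication by $\eta_v$ in the Kirillov model commutes with $\SL_2(F_v)$. So it acts on this line by a scalar, and evaluation at $1$ shows that the scalar is $1$. Hence $\eta_v$ is unramified, and the generator is supported where $\eta_v=1$. By the product formula, a non-zero coefficient at $\xi$ forces $\prod_{v\mid N}\eta_v(\xi)=1$.

Now let $\xi\in\Xi$ and $v\mid N$. The choice of $N_F$ gives $v(N)>v(4\alpha\dd)$. So $N\xi/\alpha\in1+N\alpha^{-1}\dd^{-1}$ is a square in $F_v$. As $\alpha/N$ is a unit outside $N$,
\[ \prod_{v\mid N}\eta_v(\xi)=\prod_{v\mid N}\eta_v(\alpha/N)=\prod_{v\mid\infty}\eta_v(\alpha/N)=\operatorname{sign}N_{F/\QQ}(\alpha)=-1 . \]

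b) We first check that the newform $\pi$ has no non-trivial self-twist. Otherwise it is induced from a Hecke character $\theta$ of a quadratic extension $E/F$. The quotient of $\theta$ by its conjugate is a unitary algebraic Hecke character, and it has infinite order because $b_1\ge2$. Such characters exist only if $E$ contains a CM field. Then $E$ is totally imaginary, and $\pi$ has CM.

For $v\mid N$, let $\delta_v$ generate $\dd_v$. The newvector of $\pi_v$ is non-zero at $\delta_v^{-1}$. Its translate by $\operatorname{diag}(N/(\alpha\delta_v),1)$ is non-zero at $\alpha/N$. The translate is fixed by the local factor of $K(N)$, because $N/(\alpha\delta_v)$ is integral and divides $N$. Multiply it by the characteristic function of $\alpha/N+\dd_v^{-1}$. This amounts to a weighted average over the integral upper unipotent matrices, which normalize $K(N)$. With these vectors at $v\mid N$ and spherical vectors elsewhere, we get a non-zero $K(N)$-fixed vector $\phi\in\pi$ whose restriction lies in $S_b(N)^\psi$.

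The average of the functions $\phi\cdot(\eta\circ\det)$, over all narrow ray class characters $\eta$ modulo $N$, equals $\phi$ on the identity component and vanishes on the other components. The terms lie in pairwise inequivalent representations, so the average is non-zero. Hence the restriction of $\phi$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cm}]
Part a) of the lemma gives $S_b(N)^\psi=0$ for $b\in\Wcal(k_0)$. By Theorem~\ref{thm-desc}, $S_{(k,u)}(N)^\psi=0$ for almost all $k\equiv k_0+m\bmod Q$. By part b), these $k$ are not in $\Kcal(N)$.
\end{proof}

\section{Descent, second stage}\label{s-second}

If the first weight is slightly smaller than $\ell$, or equal to it, Theorem~\ref{thm-DK} no longer applies. We differentiate before we divide. The result is a form of small weight whose coefficients vanish on the multiples of a prime above $\ell$.

\subsection{Non-ordinary forms}

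\begin{prop}\label{prop-nonord}
Let $d\geq 2$ and $N_F\mid N$. Fix a weight $b$ with positive entries, with $b_1=\nu+2\ge2$, and with $b_i=2$ for some $i\ne1$. Let $\ell$ be sufficiently large, and suppose that $\sigma_\lambda(1)=i$ for some $\lambda\mid\ell$. Define $b'$ by $b'_1=\ell-\nu$, $b'_i=1$, and $b'_j=b_j$ for the other $j$. If $S_{b'}(N)^\psi\ne0$, then some non-CM newform in $\Pi_b(N)$ is not ordinary at $\ell$.
\end{prop}

We give the proof in three parts. By assumption there is a non-zero $f\in S_{b'}(\kappa_\lambda)$ whose $q$-expansion is supported in $\Xi$. The embeddings $\tau_1$ and $\tau_i$ pull $\lambda$ back to the same prime $\lf$ of $\Ocal$.

\subsubsection{A coefficient prime to $\lf$}
We claim that $a_f(\xi)\ne0$ for some $\xi$ prime to $\lf$. Otherwise $\Theta_if=0$. Since $b'_i=1$, Theorem~\ref{thm-theta} shows that $H_i$ divides $f$. The quotient is a non-zero cusp form of weight $b-(2\nu+2)e_1$. This weight does not depend on $\ell$, and its first entry is $-\nu\le0$. There are no non-zero cusp forms of such a weight in characteristic zero, hence none over $\kappa_\lambda$ when $\ell$ is large. This proves the claim.

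\subsubsection{Differentiation}
We need Bol's operator in characteristic $\ell$. The construction is the usual one for the dual BGG complex (compare \cite[\S2]{TX}), twisted by $\omega_1^\ell$.

Let $\Hcal$ be the $\tau_1$-component of the first de Rham cohomology of the universal abelian scheme over $X_{\kappa_\lambda}$. It is an extension of $\omega_1^{-1}$ by $\omega_1$. The Kodaira--Spencer isomorphism identifies $\Omega^1$ with $\bigoplus_j\omega_j^2$. Let $\nabla$ be the Gauss--Manin connection followed by the projection to $\omega_1^2$. It preserves $\omega_j$ for $j\ne1$. The bundle $\omega_1^\ell$ has a connection for which $\ell$-th powers are horizontal. So $\nabla$ is defined on
\[ \operatorname{Sym}^\nu\Hcal\otimes\Ncal,\qquad\text{where }\ \Ncal=\omega_1^\ell\otimes\bigotimes_{j\ge2}\omega_j^{b'_j}. \]
The Hodge filtration of this bundle has smallest step $\omega_1^\nu\otimes\Ncal$ and last quotient $\omega^{b'}$. The maps that $\nabla$ induces between consecutive graded pieces are $1,2,\dots,\nu$ times an isomorphism. As $\ell>\nu$, the section $f$ has a unique lift $\tilde f$ for which $\nabla\tilde f$ lies in $\omega_1^\nu\otimes\Ncal\otimes\omega_1^2$. Then $\nabla\tilde f$ is a modular form of weight $b'+(2\nu+2)e_1$.

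To find its $q$-expansion at a cusp, let $\partial q^\xi=\tau_1(\xi)q^\xi$. On the Tate object the canonical generator of $\Ncal$ is horizontal, and $\Hcal$ has a basis $\varepsilon_0,\varepsilon_1$ such that $\varepsilon_0$ generates $\omega_1$, $\nabla_\partial\varepsilon_0=\varepsilon_1$ and $\nabla_\partial\varepsilon_1=0$; see \cite{Ka}. Hence
\[ \tilde f=\sum_{s=0}^\nu\frac{(-1)^s\partial^sf}{s!}\,\varepsilon_0^s\,\varepsilon_1^{\nu-s},\qquad\nabla_\partial\tilde f=\frac{(-1)^\nu\partial^{\nu+1}f}{\nu!}\,\varepsilon_0^\nu . \]
In particular, $\nabla\tilde f$ is a cusp form.

The weight of $\nabla\tilde f$ has first entry $\ell+\nu+2$ and $i$-th entry $1$. By Theorem~\ref{thm-DK} we can divide by $H_i$. After rescaling we obtain $g\in S_b(\kappa_\lambda)$ with
\[ a_g(\xi)=\tau_1(\xi)^{\nu+1}a_f(\xi). \]
So $g$ is non-zero, its coefficients are supported in $\Xi$, and they vanish on the multiples of $\lf$.

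\subsubsection{Hecke eigenvalues}
Independently of $\ell$, fix a basis $g_1,\dots,g_n$ of $S_b(N)^\psi$ inside $S_b(R)$, and indices $\xi_1,\dots,\xi_n$ such that the matrix $A=(a_{g_s}(\xi_t))_{s,t}$ is invertible. For large $\ell$, the $\xi_t$ are prime to $\ell$, the determinant of $A$ is a unit at $\lambda$, $\ell\nmid N_1$, and $\ell$ is not exceptional for $b$. Then $g$ is a non-trivial linear combination of the reductions of the $g_s$. In particular, $n\ge1$.

Choose $h\ge1$ such that $\lf^h$ has a totally positive generator $\beta\equiv1\bmod N_1$, and put $A'=(a_{g_s}(\beta\xi_t))_{s,t}$. The coefficients of $g$ at the $\beta\xi_t$ vanish. Hence $\det(A'A^{-1})$ is divisible by $\lambda$.

If $g'$ is the restriction of a $K(N_1)$-fixed vector in $\pi$, and $\xi$ is prime to $\lf$, then
\[ a_{g'}(\beta\xi)=\mu_\pi\,a_{g'}(\xi),\qquad\mu_\pi=t_\pi(\lf^h)\prod_j\tau_j(\beta)^{(b_j-1)/2}. \]
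The projection onto $S_b(N)^\psi$ preserves the set of such restrictions from a given $\pi$. So $S_b(N)^\psi$ has a basis of restrictions from newforms in $\Pi_b(N)$, and these newforms do not have CM, by Lemma~\ref{lem-cm}a). The eigenvalues of $A'A^{-1}$ are the corresponding $\mu_\pi$.

Let $v$ be a valuation of $\overline\QQ$ above $\lambda$. We have $s=s(\lf,v)\ge b_1-1>0$. If $\pi$ is ordinary at $\ell$, its Satake parameters at $\lf$ have valuations $\pm s/2$, since their product is a root of unity. Then $v(t_\pi(\lf^h))=-hs/2$, and $v(\mu_\pi)=0$. This cannot hold for all the eigenvalues. Proposition~\ref{prop-nonord} follows. \qed

\subsection{Proof of Theorem~\ref{thm-ord}}
a) Fix $\nu$ with $0\le\nu<Q$. Let $\Zcal$ consist of the primes at which some non-CM newform in one of the $\Pi_b(N)$, $b\in\Wcal(\nu+2)$, is not ordinary, and of the primes that are too small for Proposition~\ref{prop-nonord} in one of these weights. By assumption, $\Zcal$ has density zero. Proposition~\ref{prop-large}, with $k_0=-\nu$, gives
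\[ S_{(k,u)}(N)\preceq S_{(\ell'-\nu,u)+e_i}(N) \]
for almost all $k\equiv m-\nu\bmod Q$, where $\ell'\notin\Zcal$ and $\sigma_{\lambda'}(1)=i'$. Apply Proposition~\ref{prop-nonord} to the weight $(\nu+2,u)+e_i+e_{i'}$, the prime $\ell'$ and the index $i'$. It shows that $\psi$ does not occur on the right. By Lemma~\ref{lem-cm}b), $k\notin\Kcal(N)$. As $\nu$ varies, all classes modulo $Q$ are covered.

b) If $\ell\nmid N_0$ does not split completely in $F$, then for every $i\ne1$ there is a $\lambda\mid\ell$ with $\sigma_\lambda(1)=i$, because $G=\Sd$. Take a sufficiently large prime $\ell_d$ as in the hypothesis. By Proposition~\ref{prop-nonord}, with $i=d$, the character $\psi$ does not occur in weight $(\ell_d-\nu,2,\dots,2,1)$.

Now apply Lemma~\ref{lem-step} successively with $i=d-1,\dots,4$. Each time we use a prime $\ell_i$ that does not split completely and is not exceptional for the weight reached so far. We find that $\psi$ does not occur in weight $(k_0,2,2,1,\dots,1)$, where
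\[ k_0=\ell_4+\dots+\ell_d-\nu\equiv\nu+d-1\bmod2 . \]
Theorem~\ref{thm-desc}, in case (B), and Lemma~\ref{lem-cm}b) complete the proof. \qed

\section{Special fields}

\subsection{A cubic field}
Let $F$ be the cubic field of discriminant $148$. It has $G=\mathfrak S_3$ and narrow class number one. The Shimura curve of a maximal order in the quaternion algebra over $F$ that is ramified at just two infinite places has genus zero; see the tables in \cite{Vo}. By the Jacquet--Langlands correspondence, $S_{(2,2,2)}(\SL_2(\Ocal))=0$. So \eqref{intro}, with $k_0=2$, shows that $S_{(k,1,1)}(\SL_2(\Ocal))=0$ for almost all even $k$. For odd $k$ the space vanishes because of the action of $-1$. This is the example in (ii) of the introduction.

\subsection{Real quadratic fields}
For $d=2$ there is only one place of weight one, so only one prime can be removed from $k$. Lemma~\ref{lem-step} and Proposition~\ref{prop-nonord} still give information for $k$ close to a prime. Let $\ell$ be inert in $F$ and sufficiently large in terms of $N$. Then
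\[ S_{(\ell+2,1)}(N)\preceq S_{(2,2)}(N). \]
If moreover $N_F\mid N$ and the non-CM newforms in $\Pi_{(2,2)}(N)$ are ordinary at $\ell$, then every newform of weight $(\ell,1)$ with conductor dividing $N$ has CM.

\begin{thebibliography}{MRT}

\bibitem[AG]{AG} F.~Andreatta, E.\,Z.~Goren: \emph{Hilbert modular forms: mod $p$ and $p$-adic aspects;} Mem. Amer. Math. Soc. 173 (2005), no.~819.

\bibitem[BM]{BM} R.\,W.~Bruggeman, R.\,J.~Miatello: \emph{Density results for automorphic forms on Hilbert modular groups II;} Trans. Amer. Math. Soc. 362 (2010).

\bibitem[CS]{CS} F.~Calegari, N.~Talebizadeh Sardari: \emph{Vanishing Fourier coefficients of Hecke eigenforms;} Math. Ann. 381 (2021).

\bibitem[DK]{DK} F.~Diamond, P.~Kassaei: \emph{Minimal weights of Hilbert modular forms in characteristic $p$;} Compos. Math. 153 (2017); arXiv:1612.08725.

\bibitem[DS]{DS} F.~Diamond, S.~Sasaki: \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$;} J. Eur. Math. Soc. 25 (2023); arXiv:1712.03775.

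\bibitem[Du]{Du} W.~Duke: \emph{The dimension of the space of cusp forms of weight one;} Int. Math. Res. Not. 1995.

\bibitem[Fu]{Fu} W.~Fu: \emph{Sharp bounds for multiplicities of Bianchi modular forms;} Ann. of Math. (2024).

\bibitem[Ka]{Ka} N.\,M.~Katz: \emph{$p$-adic $L$-functions for CM fields;} Invent. Math. 49 (1978).

\bibitem[LS]{LS} K.-W.~Lan, J.~Suh: \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties;} Adv. Math. 242 (2013).

\bibitem[Ma]{Ma} S.~Marshall: \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$;} Ann. of Math. 175 (2012).

\bibitem[MRT]{MRT} K.~Matom\"aki, M.~Radziwi{\l\l}, T.~Tao: \emph{Correlations of the von Mangoldt and higher divisor functions I. Long shift ranges;} Proc. Lond. Math. Soc. 118 (2019); arXiv:1707.01315.

\bibitem[MS]{MS} R.~Moy, J.~Specter: \emph{There exist non-CM Hilbert modular forms of partial weight one;} Int. Math. Res. Not. 2015; arXiv:1407.3872.

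\bibitem[Ra]{Ra} M.~Rapoport: \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal;} Compos. Math. 36 (1978).

\bibitem[Sh]{Sh} G.~Shimura: \emph{The special values of the zeta functions associated with Hilbert modular forms;} Duke Math. J. 45 (1978).

\bibitem[St]{St} E.~Stubley: \emph{Classical forms of weight one in ordinary families;} J. Th\'eor. Nombres Bordeaux 35 (2023).

\bibitem[TX]{TX} Y.~Tian, L.~Xiao: \emph{$p$-adic cohomology and classicality of overconvergent Hilbert modular forms;} Ast\'erisque 382 (2016).

\bibitem[Vo]{Vo} J.~Voight: \emph{Shimura curves of genus at most two;} Math. Comp. 78 (2009).

\end{thebibliography}

\end{document}
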